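\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}

\title[Elliptic dynamics beyond the $C^2$ topology]
{Hamiltonian elliptic dynamics on symplectic $4$-manifolds beyond the $C^2$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Newhouse dichotomy for Hamiltonians on compact symplectic $4$-manifolds in the $C^{2+\alpha}$ topology, for a universal $\alpha>0$.
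If a regular energy surface of a smooth Hamiltonian is not Anosov, then a $C^{2+\alpha}$-small perturbation has an elliptic closed orbit of the same energy through any given open set that meets the surface.
The proof includes a $C^{2+\alpha}$ closing lemma, valid on every regular energy surface.
It also follows that a $C^{1+\alpha}$-generic area-preserving surface diffeomorphism is Anosov or has dense elliptic periodic points.
\end{abstract}

\maketitle

\section{Introduction}

What a typical Hamiltonian flow looks like depends on how the size of a perturbation is measured. Much is known in the $C^2$ topology on Hamiltonians, which is the $C^1$ topology on vector fields and maps. There a local perturbation can be rescaled at no cost. This is false in any finer H\"older topology, and few generic properties have been carried over.

The Newhouse dichotomy is a case in point. In the lowest dimension it says that a generic conservative system is Anosov or has dense elliptic closed orbits. It goes back to~\cite{N} for $C^1$ symplectomorphisms, with refinements in~\cite{A,SX} and a version for divergence-free $3$-flows in~\cite{BD}. Bessa and Lopes Dias~\cite{BL} proved it for $C^2$-generic Hamiltonians on $4$-manifolds. Later work deals with higher dimensions~\cite{BRT} and with geodesic flows~\cite{CM,KS}. All these results use perturbations that are small only in the $C^1$ topology of the vector field or map. We know of no earlier proof of the dichotomy in a finer topology.

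Even the creation of closed orbits is delicate beyond the $C^2$ closing lemma of Pugh and Robinson~\cite{PR}. Floer theory gives $C^\infty$ closing lemmas for Reeb flows in dimension three~\cite{I}, for area-preserving surface maps~\cite{AI,CPZ,EH} and, most recently, near stable energy surfaces with rational symplectic class~\cite{CEP}. These theorems do not cover general energy surfaces, and they do not say that the orbits found are elliptic. Moreover, Herman~\cite{He} gave a Hamiltonian on a symplectic $4$-torus such that, for $r$ large, no $C^r$-small perturbation has closed orbits in a fixed interval of energies. So the dichotomy is false in high regularity.

We show that it remains true above $C^2$. A bump of radius $\rho$ and $C^2$ size $\epsilon$ has $C^{2+\alpha}$ size $\epsilon\rho^{-\alpha}$. Our task is thus to close orbits, and to make them elliptic, with bumps whose radii are at least a fixed power of $\epsilon$. There are three steps.
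First, we close very good returns by a lemma on Lagrangian subspaces. Roughly, two points of the orbit can either be moved apart cheaply or be given the same push.
Second, we show that any return can be closed or traded for a better one, and boundedly many trades lead back to the first step.
Third, we shorten a weakly hyperbolic closed orbit until its weakest stretch is polynomially far from the rest, and we rotate along that stretch.

Several ingredients are classical. The selection of a return and the spreading of a push along a tube are Pugh's~\cite{P,PR}. Shortcuts in pseudo-orbits are used as in Hayashi~\cite{Ha}, and most contracted directions as in Benedicks and Carleson~\cite{BC}. Destroying weak hyperbolicity by rotations is Ma\~n\'e's strategy~\cite{Ma}, also followed in~\cite{BD,BL}. Our spectral form of it is in the spirit of Johnson~\cite{J}.

\medskip

Let $(M,\omega)$ be a compact symplectic $4$-manifold, possibly with boundary. Hamiltonians are taken locally constant on $\partial M$, and smooth means $C^\infty$. By a regular energy surface we mean a connected component of a level set that avoids $\partial M$ and the critical points. It is called Anosov if it is a hyperbolic set of the flow. Throughout the paper
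$$
0\le\alpha\le\alpha_0:=10^{-15}.
$$

\begin{maintheorem}\label{thm 1}
Let $\EE$ be a regular energy surface of a smooth Hamiltonian $H$, and let $U\subset M$ be an open set meeting $\EE$. If $\EE$ is not Anosov, then $H$ is a $C^{2+\alpha}$ limit of smooth Hamiltonians having an elliptic closed orbit of energy $H(\EE)$ through $U$.
\end{maintheorem}

In~\cite[Theorem 1]{BL} the surface is assumed not to be a limit of Anosov surfaces, and the approximation is $C^2$. That statement follows from the case $\alpha=0$ after smoothing $H$.

Write $\HH^{2+\alpha}$ for the closure of the smooth Hamiltonians in the $C^{2+\alpha}$ norm. It is a separable Banach space.

\begin{maintheorem}\label{thm 2}
For a generic $H\in\HH^{2+\alpha}$ there is a residual set of energies $e$ such that every component of $H^{-1}(e)$ is regular, and either is Anosov or is the closure of its elliptic closed orbits. The Anosov surfaces and the elliptic closed orbits of $H$ together are dense in $M$.
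\end{maintheorem}

On the way we prove a closing lemma with no contact, stability or rationality hypothesis.

\begin{maintheorem}\label{thm 3}
Let $\EE$ be any regular energy surface of a smooth Hamiltonian $H$, and let $U$ be an open set meeting $\EE$. Then $H$ is a $C^{2+\alpha}$ limit of smooth Hamiltonians having a closed orbit of energy $H(\EE)$ through $U$.
\end{maintheorem}

By suspension, Newhouse's original theorem on surfaces holds in the $C^{1+\alpha}$ topology (Corollary~\ref{maps}). Theorem~\ref{thm 1} also sharpens, for smooth $H$, Vivier's theorem~\cite{V} that robustly transitive energy surfaces are Anosov: robustness under smooth $C^{2+\alpha}$-small perturbations is enough. Indeed, after a $C^\infty$-small perturbation an elliptic orbit is surrounded by KAM tori, which rule out transitivity.

Herman's example shows that all three theorems need an upper bound on the regularity. We do not determine the optimal bound. Our $\alpha_0$ comes from generous choices of exponents. What matters is that it is positive and independent of $M$, $\omega$ and $H$.

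\medskip

Section~\ref{section:prelim} sets up the perturbations. Theorem~\ref{thm 3} is proved in section~\ref{section:closing}, Theorem~\ref{thm 1} in section~\ref{section:elliptic} and Theorem~\ref{thm 2} in section~\ref{section:generic}.

\section{Preliminaries}\label{section:prelim}

\subsection{Notations and basic definitions}

We write $X_H$ for the Hamiltonian vector field and $\Phi^t$ for the transversal linear Poincar\'e flow, that is, the linearized flow on $\ker dH/\Rr X_H$. An \emph{arc} is a piece of orbit, and its \emph{length} is its duration, always positive. On $\Rr^2$ we have $\omega(a,b)=\langle Ja,b\rangle$, where $J$ is the rotation by $\pi/2$.

Until section~\ref{section:generic} we fix a smooth $H$ and a regular energy surface $\EE\subset H^{-1}(0)$. Cover $\EE$ by finitely many symplectic flowboxes, cut their cross-sections into small overlapping discs, and slide these along the flow until they are disjoint. This gives a finite union of open discs $\Sigma\subset\EE$ such that:
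\begin{itemize}
\item the discs have disjoint neighborhoods with Darboux coordinates $(t,E,z)$, $|t|,|E|<t_0$, in which $H=E$, $X_H=\partial_t$ and $\Sigma=\{t=E=0\}$;
\item an open set $\Sigma_0$ with compact closure in $\Sigma$ meets every arc of length $T_0$ in $\EE$.
\end{itemize}
After translating the coordinates $z$, we regard $\Sigma$ as an open subset of $\Rr^2$. Let $\Sigma_a$ be the $a\rho_0$-neighborhood of $\Sigma_0$, with $\rho_0$ so small that $\Sigma_4\subset\Sigma$. Balls $B(z,r)$ are planar discs. An arc with both ends in $\Sigma$ has length at least $t_0$.

The letter $C$ denotes positive constants that depend only on these data and may change from line to line. We will use the interpolation inequality
\begin{equation}\label{interp}
\|h\|_{C^{2+\alpha}}\le C\|h\|_{C^2}^{1-\alpha}\|h\|_{C^3}^{\alpha}.
\end{equation}

Fix a cut-off function $\chi(E)$ equal to $1$ near $0$. Fix smooth functions $\beta_1(t)$, $\beta_2(t)$ of integral $1$, supported in $(-t_0,-t_0/2)$ and $(-t_0/2,0)$. For $h_1,h_2\in C_c^\infty(\Sigma_3)$, always assumed $C^2$-small, put
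$$
H[h_1,h_2]=H+\chi(E)\big(\beta_1(t)h_1(z)+\beta_2(t)h_2(z)\big),
\qquad H[h]=H[h,0].
$$
In the flowboxes the continuation of $\EE$ is the graph $E=-\beta_1h_1-\beta_2h_2$, which contains $\Sigma$. We only consider orbits on this surface. Let $\phi_h$ be the time-one map of $h$ on $\Rr^2$. The effect of the perturbation is that an orbit about to cross $\Sigma$ at $y$ crosses it at $\phi_{h_2}\phi_{h_1}(y)$ instead.

\subsection{Steps and loops}

Fix $h$, possibly zero, and let $\Lambda=\max\{1,\|h\|_{C^3}\}$. Every arc of $H[h]$ of length $T_0+1$ meets $\Sigma_1$. A \emph{step} is an arc of $H[h]$ of length at most $T_0+2$ with both ends in $\Sigma_3$. It may cross $\Sigma$ in between. Its holonomy $f$ is an area-preserving map defined on a disc of uniform radius. It satisfies $\|Df\|\le C$ and $\|D^2f\|\le C\Lambda$, and its flight time is $C$-Lipschitz. Recall that $\|A^{-1}\|=\|A\|$ for $A\in SL(2,\Rr)$.

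\begin{lemma}\label{linear}
Consider $m$ consecutive steps of the forward or backward orbit of $z$. Let $P_j$ be the holonomy along the first $j$ of them and $A_j=DP_j(z)$. Suppose that $\|A_j\|\le L$ for $0\le j\le m$ and $C\Lambda mL^3s\le\eta\le1/4$. Then each $P_j$ is defined and injective on $B(z,s)$, where
$$
|P_jy-P_jy'-A_j(y-y')|\le\eta L|y-y'|.
$$
If $B(y,r)\subset B(z,s)$, then $P_j(B(y,r))\supset B(P_jy,r/(2L))$.
\end{lemma}

\begin{proof}
It suffices to show that $X_j=A_j^{-1}DP_j$ is $\eta$-close to $I$ on $B(z,s)$. If this holds up to $j$, then $|P_jy-P_jz|\le2Ls$, and so $\|X_{j+1}X_j^{-1}-I\|\le C\Lambda L^3s$. The claim follows by induction.
\end{proof}

A \emph{loop} is a cyclic sequence of steps, with initial points $x_j$ and holonomies $f_j$, $j\in\Zz/n\Zz$. Its \emph{jumps} are the vectors $x_j-f_{j-1}(x_{j-1})$. If each $x_j$ is displaced by a small vector $w_j$, the jumps become
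\begin{equation}\label{jumps}
g_j(w)=g_j(0)+(\sL w)_j+O(\Lambda|w_{j-1}|^2),
\end{equation}
where $(\sL w)_j=w_j-Df_{j-1}(x_{j-1})w_{j-1}$. The operator $\sL$ acts on $n$-periodic sequences and on $\ell^2(\Zz,\Rr^2)$. Put $\sN=I-\frac12\sL$. In both spaces
\begin{equation}\label{green}
\langle\sN v,J\sL w\rangle=\langle J\sL v,\sN w\rangle .
\end{equation}
To see this, note that $\sN+\frac12\sL=I$ and $\sN-\frac12\sL=I-\sL$ both preserve the form $\sum_j\omega(v_j,w_j)$, and subtract the two identities.

\begin{lemma}\label{newton}
Suppose that a loop has jumps at most $\epsilon$, and that $\sL$ has an inverse of norm at most $G\ge1$ on periodic sequences with the sup norm. If $C\Lambda G^2\epsilon\le1$, then a displacement of size at most $2G\epsilon$ turns the loop into a closed orbit.
\end{lemma}

\begin{proof}
By \eqref{jumps}, the map $w\mapsto w-\sL^{-1}g(w)$ sends the closed ball of radius $2G\epsilon$ into itself. So it has a fixed point.
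\end{proof}

\subsection{Perturbation lemmas}

\begin{lemma}\label{push}
Let $Y\subset\Sigma_2$ have at most $n$ points and let $0<r<\rho_0$. Let $g_y$, $y\in Y$, be vectors with $|g_y|\le F\le r/10$ and $g_y=g_{y'}$ whenever $|y-y'|\le r$. Then there is $h$ supported in $\bigcup_{y} B(y,r/3)$ with $\phi_h(y)=y+g_y$ on $Y$ and
$$
\|h\|_{C^2}\le CnF/r,\qquad \|h\|_{C^3}\le CnF/r^2 .
$$
\end{lemma}

\begin{proof}
Split $Y$ into the classes generated by the relation $|y-y'|\le r$. Each class has diameter at most $nr$ and carries a single vector $g$. Take the affine function with Hamiltonian vector field $g$ that vanishes at one point of the class. Multiply it by the indicator of the $r/4$-neighborhood of the class, mollified at scale $r/20$. These products have disjoint supports, and $h$ is their sum.
\end{proof}

When $n=1$ we call this a \emph{push of radius $r$} from $y$ to $y+g_y$. Cutting off a multiple of $|z-y|^2$ in the same way gives the following.

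\begin{lemma}\label{rotate}
Let $y\in\Sigma_2$, $0<r<\rho_0$ and $\theta\in\Rr$. There is $h$ supported in $B(y,r/3)$, with $h(y)=0$, such that $\phi_h$ is the rotation by $\theta$ about $y$ near $y$, and $\|h\|_{C^2}\le C|\theta|$, $\|h\|_{C^3}\le C|\theta|/r$.
\end{lemma}

\subsection{Types of closed orbits}\label{types}

Let $A\in SL(2,\Rr)$ be the linearized return map of a closed orbit over its least period. The orbit is \emph{elliptic}, \emph{parabolic} or \emph{hyperbolic} when $|\operatorname{tr}A|$ is smaller than, equal to or larger than $2$. The first and last types persist under $C^2$-small changes of the Hamiltonian and small changes of the energy.

Composing $A$ with the rotation by $\theta$ gives the trace $(\operatorname{tr}A)\cos\theta+c\sin\theta$ for some constant $c$. Hence an arbitrarily small rotation of suitable sign, at one crossing, makes a parabolic orbit elliptic.

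\section{Proof of Theorem \ref{thm 3}}\label{section:closing}

In this section all arcs and steps belong to $H$, so $\Lambda=1$.

\subsection{A lemma on Lagrangian subspaces}

Give $V=(\Rr^2)^n$ and $V\times V$ their Euclidean norms, and let
$$
\Omega\big((q,p),(q',p')\big)=\langle q,p'\rangle-\langle p,q'\rangle .
$$
For a partition of $\{1,\dots,n\}$, let $G\subset V$ be the space of vectors that are constant on each class. Let $\Pi\colon V\to G^\perp$ be the orthogonal projection, and let $\pi(q,p)=\Pi p$.

\begin{lemma}\label{lagrangian}
Let $\LL\subset V\times V$ be a Lagrangian subspace and $\kappa=10^{-2}n^{-3}$. There is a partition such that, with $\KK=\LL\cap(V\times G)$:
\begin{enumerate}
\item if $a,b$ lie in different classes, some unit vector $(q,p)\in\KK$ has $|q_a-q_b|>\kappa$;
\item the map $\pi\colon\LL\to G^\perp$ has a linear right inverse $T$ with $\|T\|\le2$.
\end{enumerate}
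\end{lemma}

\begin{proof}
Start from the partition into points. As long as (1) fails for some pair, merge the two classes of that pair. This ends after fewer than $n$ mergers, with a partition satisfying (1). Let $V=G_0\supset G_1\supset\cdots$ and $\KK_0\supset\KK_1\supset\cdots$ be the successive spaces. Put $\kappa'=1/(100n)$.

Let $\zeta=(q,p)\in\KK_{k-1}$. Each pair $a,b$ used in the first $k$ mergers satisfies $|q_a-q_b|\le\kappa|\zeta|$. Hence $\dist(q,G_k)\le n^{3/2}\kappa|\zeta|\le\kappa'|\zeta|$. So for a unit vector $d\in G_{k-1}\cap G_k^\perp$, the functional $\Omega(\cdot,(0,d))$ has norm at most $\kappa'$ on $\KK_{k-1}$. This means that $(0,d)$ is within $\kappa'$ of the symplectic complement of $\KK_{k-1}$, which is
$$
\LL+(G_{k-1}^\perp\times\{0\}).
$$

Choose an orthonormal basis $(d^i)$ of $G^\perp$ with $d^i\in G_{k(i)-1}\cap G_{k(i)}^\perp$. By the above there are $(q^i,p^i)\in\LL$ such that $|p^i-d^i|\le\kappa'$ and the projection of $q^i$ on $G_{k(i)-1}$ has norm at most $\kappa'$.

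It remains to bound the other components of $q^i$. These are the $\langle q^i,d^l\rangle$ with $k(l)<k(i)$. For such $l$ we have $d^i\in G_{k(l)-1}$, so $|\langle q^l,d^i\rangle|\le\kappa'$. Since $\LL$ is Lagrangian, $\langle q^i,p^l\rangle=\langle q^l,p^i\rangle$. With $\mu=\max_i|q^i|$ we get $|\langle q^i,d^l\rangle|\le\kappa'(1+2\mu)$. Therefore
$$
\mu\le\kappa'+\sqrt{2n}\,\kappa'(1+2\mu),
\qquad\text{so}\qquad \mu\le3\sqrt{2n}\,\kappa' .
$$
The linear map $T'\colon d^i\mapsto(q^i,p^i)$ thus differs from $d\mapsto(0,d)$ by at most $8n\kappa'<1/10$ in norm. Take $T=T'(\pi T')^{-1}$.
\end{proof}

\subsection{Very good returns}

\begin{proposition}\label{liouville}
Let $N$ be large. Let $\gamma$ be an arc of length at most $N$ whose ends lie in $\Sigma_1$, at distance at most $N^{-40}$. Then there is $h$ with $\|h\|_{C^2}\le N^{-1}$ and $\|h\|_{C^3}\le N^{26}$ such that $H[h]$ has a closed orbit within Hausdorff distance $C/N$ of $\gamma$.
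\end{proposition}

\begin{proof}
The arc crosses $\Sigma$ at most $CN$ times. So we can choose $c\in(1,3/2)$ such that no crossing $y$ has $|\dist(y,\Sigma_0)-c\rho_0|\le N^{-2}$. Cut $\gamma$ at all its crossings with $\Sigma_c$. We get a loop with $n\le CN$ steps and a single jump, of size at most $N^{-40}$. Set
$$
R=N^{-20},\qquad r=N^{-27},\qquad F=N^{-30}.
$$
To a displacement $w\in V$ associate $\zeta=(q,p)=(\sN w/R,\ J\sL w/F)$. Then
\begin{equation}\label{w}
w=Rq+\tfrac12FJ^{-1}p .
\end{equation}
So $w\mapsto\zeta$ is injective, and its image $\LL$ is Lagrangian by \eqref{green}. Apply Lemma~\ref{lagrangian} to $\LL$.

We claim that some $\zeta^0=(q^0,p^0)$ in the unit ball of $\KK$ satisfies
\begin{equation}\label{apart}
|x_a-x_b+R(q^0_a-q^0_b)|>2r
\quad\text{for all $a,b$ in different classes.}
\end{equation}
By (1), the vectors that fail for a given pair lie in a slab of width $4r/(\kappa R)$. In dimension at most $2n$, a slab of width $\tau$ occupies at most a fraction $n\tau$ of the unit ball. The total fraction that fails is at most $200n^6N^{-7}<1$, which proves the claim.

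By \eqref{jumps} and \eqref{w}, for $|\zeta|\le2$ we have
$$
Jg(w)/F=p+e(\zeta),\qquad |e(\zeta)|\le C(N^{-40}+R^2)/F\le CN^{-10},
$$
with $e$ continuous. Brouwer's theorem gives $v\in G^\perp$ with $|v|\le CN^{-10}$ and $v=-\Pi e(\zeta^0+Tv)$. Take $\zeta=\zeta^0+Tv$. Then $\Pi(p+e(\zeta))=0$. That is, the jumps $g_j=g_j(w)$ are constant on each class. Also $|g_j|\le2F$.

The displaced steps end at the points
$$
y_j=x_j+w_j-g_j=x_j+Rq_j^0+O(N^{-30}).
$$
By \eqref{apart}, points in different classes are more than $r$ apart. Lemma~\ref{push} gives $h$ with $\phi_h(y_j)=x_j+w_j$, $\|h\|_{C^2}\le CN^{-2}$ and $\|h\|_{C^3}\le CN^{25}$.

No displaced step crosses the support of $h$ between its ends. Otherwise the original step would have an interior crossing within $CR$ of some $x_j$. By the choice of $c$ this crossing would lie in $\Sigma_c$, where all crossings were cut. Hence the displaced steps join up to a closed orbit of $H[h]$.
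\end{proof}

\subsection{Arbitrary returns}

Let $D=10^{11}$.

\begin{proposition}\label{closing}
Let $z_*\in\Sigma_0$. For arbitrarily small $\epsilon>0$ there is $h$ with $\|h\|_{C^2}\le\epsilon$ and $\|h\|_{C^3}\le\epsilon^{-D}$ such that $H[h]$ has a closed orbit passing within $\epsilon$ of $z_*$.
\end{proposition}

By \eqref{interp} such an $h$ has $\|h\|_{C^{2+\alpha}}\le C\epsilon^{1/2}$. Taking $z_*$ on the orbit of a point of $U\cap\EE$, we obtain Theorem~\ref{thm 3}.

\begin{proof}
Let $\lambda$ be a large integer and $Q=\lambda^{10^{-6}}$. We look for $h$ with
\begin{equation}\label{goal}
\|h\|_{C^2}\le Q^{-1/2},\qquad\|h\|_{C^3}\le\lambda^{20000},
\end{equation}
and a closed orbit of $H[h]$ passing within $1/\lambda$ of $z_*$. This gives the statement with $\epsilon=Q^{-1/2}$. Suppose that there is no such $h$.

Put $B_0=B(z_*,\lambda^{-201})$ and $N=\lambda^{405}$. Proposition~\ref{liouville}, applied with $\lambda^5$ and with $N$, yields:
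\begin{enumerate}
\item[(a)] every arc with both ends in $B_0$ is longer than $\lambda^5$;
\item[(b)] if an arc of length at most $N$ meets $B_0$ and has its ends in $\Sigma_1$, then these are more than $\lambda^{-16200}$ apart.
\end{enumerate}

\smallskip
\noindent\emph{The induction.}
For $0\le k\le32000$, call $B=B(z,s)$ a \emph{$k$-disc} if $z\in\Sigma_{1/2}$ and, for some $\delta>0$:
\begin{enumerate}
\item[(i)] $s\le\lambda^{-201}$, $\ \delta\le\lambda^{-202-k/2}$ and $s/\delta\ge\lambda Q^{-6k}$;
\item[(ii)] some holonomy maps $B$ into $B_0$, with a flight time that has absolute value at most $Ck\lambda^4$ and varies by at most $k/\lambda$;
\item[(iii)] some arc $\gamma_0$ of length at most $N/2+k$ has both ends in $B(z,\delta)$.
\end{enumerate}
Notice that (i) implies $s/\delta\ge\lambda^{1/2}$.

The disc $B_0$ is a $0$-disc with $\delta=\lambda^{-202}$. Indeed, the flow preserves a finite volume on $\EE$, so a disc of radius $\delta$ meets itself again within time $C\delta^{-2}$.

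Let $B$ be a $k$-disc, and move the ends of an arc from $B$ to $B$ by the holonomy in (ii). By (a),
\begin{equation}\label{long}
\text{arcs with both ends in $B$ are longer than $\lambda^5/2$ and meet $B_0$.}
\end{equation}
For the last assertion, observe that both ends move in the same time direction, by much less than the length of the arc. Now (b) gives $2\delta>\lambda^{-16200}$. In particular there is no $32000$-disc. We reach a contradiction by showing that a $k$-disc $B$ with $k<32000$ produces a $(k+1)$-disc.

\smallskip
\noindent\emph{Tubes.}
For $j\in\Zz\setminus\{0\}$ let $P_j$ be the holonomy from $z$ to the $j$-th visit of its orbit to $\Sigma_0$. Let $P_0$ be the identity, $A_j=DP_j(z)$ and $\ell=\lambda^4$. Let $I\subset[-\ell,\ell]$ be an interval of integers, containing $0$, on which $\|A_j\|\le C\lambda$. Lemma~\ref{linear} applies on $B$ for $j\in I$, with $\eta=\lambda^{-100}$.

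For $y\in B$ consider the arc through the points $P_jy$, $j\in I$, and label it by $y$. By \eqref{long} these arcs are simple and pairwise disjoint. So the sets $P_j(B)$, $j\in I$, are disjoint too. If $h$ is supported in their union, an orbit of $H[h]$ that enters this tube with label $y$ leaves it with label $\psi(y)$. Here $\psi$ is the composition, in the order of time, of the maps $\psi_j=P_j^{-1}\phi_hP_j$.

Let $\gamma\subset\gamma_0$ be an arc from $x\in B$ to $x'\in B$. Call its other visits to $B$ \emph{intermediate}. Suppose that
\begin{equation}\label{close}
\psi(x')=x\quad\text{and every $\psi_j$ fixes all intermediate visits.}
\end{equation}
Then $H[h]$ has a closed orbit within $C\lambda s$ of $\gamma$. By \eqref{long} it passes within $1/\lambda$ of $z_*$. Hence \eqref{goal} and \eqref{close} cannot hold together.

\smallskip
\noindent\emph{Slow growth is impossible.}
Suppose that $\|A_j\|\le\lambda$ for $0\le j\le\ell$. Start with $\gamma=\gamma_0$ and put $d=|x-x'|$. If an intermediate visit lies within $d/4$ of the segment $[x,x']$, it lies within $3d/4$ of one of the ends. In that case replace $\gamma$ by the subarc between the visit and that end. After finitely many replacements there is no such visit. The ends have stayed in $B(z,10\delta)$, and $d>\lambda^{-16200}$ by (b).

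Let $y_j=x'+\frac j\ell(x-x')$. For $1\le j\le\ell$ make a push of radius $d/(10\lambda)$ from $P_jy_{j-1}$ to $P_jy_j$. It has size at most $2d\lambda^{-3}$ and is supported in $P_j(B(y_{j-1},d/5))$. The sum $h$ of these pushes satisfies \eqref{close}. It also satisfies \eqref{goal}, since $\|h\|_{C^2}\le C\lambda^{-2}$ and $\|h\|_{C^3}\le C/(\lambda d)$. This is a contradiction. The same argument, with $P_{-\ell},\dots,P_{-1}$, applies to the past.

So there are least integers $m,m'\in[1,\ell]$ with $\|A_m\|>\lambda$ and $\|A_{-m'}\|>\lambda$. We use the tube with $I=[-m',m]$. Choose unit vectors $e^\pm$ with
$$
|A_me^+|\le1/\lambda,\qquad|A_{-m'}e^-|\le1/\lambda,\qquad\langle e^+,e^-\rangle\ge0 .
$$

\smallskip
\noindent\emph{Choice of the return.}
We claim that there are an arc $\gamma\subset\gamma_0$ from $x$ to $x'$ and points $y^+\in x+\Rr e^+$, $y^-\in x'+\Rr e^-$, with all four points in $B(z,CQ^4\delta)$, such that either $y^+=y^-$, or
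\begin{equation}\label{gap}
|y^+-y^-|\le4\delta\quad\text{and $\gamma$ does not visit $B(y^-,Q\delta)$.}
\end{equation}

If $|e^+-e^-|\ge Q^{-4}$, take $\gamma=\gamma_0$ and intersect the two lines.

Otherwise use orthonormal coordinates centered at $z$ in which $e^+$ is horizontal. Consider the rectangles
$$
\mathcal R_i=[-Q^4\delta,Q^4\delta]\times[-2iQ\delta,2iQ\delta],\qquad i\ge1 .
$$
Call a subarc of $\gamma_0$ \emph{$i$-admissible} if its ends lie in $\mathcal R_i$, their heights differ by at most $2\delta$, and its length is at most $2^{1-i}$ times that of $\gamma_0$. The arc $\gamma_0$ is $1$-admissible. Take an $i$-admissible $\gamma$ with $i$ maximal. Then $i\le C\log\lambda$, because lengths are at least $t_0$.

Divide $\mathcal R_{i+1}$ into at most $CiQ$ horizontal strips of height at most $2\delta$. Three visits of $\gamma$ to one strip would give an $(i+1)$-admissible arc. So $\gamma$ visits $\mathcal R_{i+1}$ at most $Q^2$ times.

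Consider the points at the height of $x$ whose abscissa has absolute value at most $Q^4\delta/2$. They form a segment of length $Q^4\delta$ whose $2Q\delta$-neighborhood lies in $\mathcal R_{i+1}$. Those within $2Q\delta$ of a visit have total length at most $4Q^3\delta$. Let $y^+$ be any other point of the segment. Let $\tau$ be the abscissa of $y^+-x'$ and put $y^-=x'+\tau e^-$. Then $|y^+-y^-|\le2\delta+|\tau|Q^{-4}\le4\delta$, and \eqref{gap} follows.

\smallskip
\noindent\emph{A better return.}
Let $\delta'=Q^5\delta/\lambda$. Let $h$ be the sum of three pushes:
\begin{itemize}
\item from $P_{-m'}x'$ to $P_{-m'}y^-$, with radius $\delta'$;
\item from $y^-$ to $y^+$, with radius $Q\delta$ (omitted if $y^-=y^+$);
\item from $P_my^+$ to $P_mx$, with radius $\delta'$.
\end{itemize}
By Lemma~\ref{linear} the first and the last have size at most $CQ^4\delta/\lambda=C\delta'/Q$. They are supported in $B(P_{-m'}x',\delta')\subset P_{-m'}(B)$ and in $B(P_mx,\delta')\subset P_m(B)$. We have $\|h\|_{C^2}\le C/Q$ and $\|h\|_{C^3}\le C/\delta'$, so \eqref{goal} holds. Also $\psi(x')=x$, and $\psi_0$ fixes the intermediate visits by \eqref{gap}.

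Since \eqref{close} must fail, some intermediate visit $x''$ satisfies
$$
|P_mx''-P_mx|<\delta'\qquad\text{or}\qquad|P_{-m'}x''-P_{-m'}x'|<\delta' .
$$
The two cases are symmetric, so consider the first. Put $z'=P_mx\in\Sigma_{1/2}$ and $s'=s/(C\lambda)$, with $C$ such that $B(z',s')\subset P_m(B)$. Then $\delta'\le\lambda^{-1/2}\delta$ and $s'/\delta'\ge Q^{-6}s/\delta$, which gives (i) for $k+1$. The flight time of $P_m$ is at most $C\lambda^4$ and varies on $B$ by at most $C\ell\lambda s\le1/\lambda$. This gives (ii), and also (iii) for the arc from $P_mx$ to $P_mx''$. So $B(z',s')$ is a $(k+1)$-disc.
\end{proof}

\section{Proof of Theorem \ref{thm 1}}\label{section:elliptic}

\subsection{Measuring hyperbolicity}

Let $\Gamma$ be a hyperbolic closed orbit of $H[h]$. Let $u(t)$ and $s(t)$ be orbits of $\Phi^t$ along $\Gamma$ that span the unstable and stable directions, with $\omega(u,s)=1$. Define $b=b(\Gamma)$ by
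$$
b^2=\max_t\ \max\Big\{|u(t)|^2\int_t^\infty|s|^2,\ \ |s(t)|^2\int_{-\infty}^t|u|^2\Big\}.
$$
Both expressions are periodic in $t$, and change by a bounded factor in bounded time. For $\tau\ge0$ we have
\begin{equation}\label{rates}
\frac1C\le|u(t)||s(t)|\le Cb,\qquad
\frac{|s(t+\tau)|}{|s(t)|},\ \frac{|u(t-\tau)|}{|u(t)|}\le Cb\,e^{-\tau/(Cb^2)} .
\end{equation}
The first inequality comes from $\omega(u,s)=1$. For the others, note that $\mathcal I(t)=\int_t^\infty|s|^2$ satisfies $|s|^2/C\le\mathcal I\le Cb^2|s|^2=-Cb^2\mathcal I'$, and similarly for $u$.

Suppose that $\Gamma$ is at $x\in\Sigma_1$ at time $0$. At crossings we identify transversal vectors with vectors of $\Rr^2$. For $g\in\Rr^2$ put
\begin{equation}\label{v}
v^g(t)=\begin{cases}\ \ \omega(u(0),g)\,s(t),&t\ge0,\\-\omega(g,s(0))\,u(t),&t<0.\end{cases}
\end{equation}
This follows $\Phi^t$, except for a jump equal to $g$ at $t=0$. It satisfies $|v^g(t)|\le Cb|g|$ by the definition of $b$, and $|v^g(t)|\le Cb^2e^{-|t|/(Cb^2)}|g|$ by \eqref{rates}. Regard $\Gamma$ as a loop by cutting it at its crossings with $\Sigma_1$. Summing the solutions \eqref{v} over all crossings inverts its operator $\sL$, and gives
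\begin{equation}\label{inverse}
\|\sL^{-1}\|_\infty\le Cb^4 .
\end{equation}

\subsection{Weakly hyperbolic orbits}

\begin{lemma}\label{spectral}
Let $(B_j)$ be a periodic sequence in $SL(2,\Rr)$, let $(\sL w)_j=w_j-B_{j-1}w_{j-1}$, and let $S\subset\Zz$ have the same period. Suppose that $v\ne0$ and $\sL v$ are finitely supported in $S$, and that $\|\sL v\|_2\le\sigma\|v\|_2$ with $\sigma\le1$. Then there is $|\theta|\le2\sigma$ such that following $B_{j-1}$ by the rotation by $\theta$, for all $j\in S$, gives a cocycle that is not hyperbolic.
\end{lemma}

\begin{proof}
The operator of a hyperbolic periodic cocycle is invertible on $\ell^2$. So we may assume that $\sL$ is invertible, for otherwise $\theta=0$ works. Let $P$ be multiplication by the indicator of $S$. By \eqref{green} the operator $P\sN(J\sL)^{-1}P$ is self-adjoint. It maps $J\sL v$ to $\sN v$, so its norm is at least $1/(2\sigma)$. Hence its spectrum contains $1/t$ for some real $t$ with $|t|\le2\sigma$.

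Apply $(J\sL)^{-1}$ to approximate eigenvectors supported in $S$. We get vectors $w$, bounded away from $0$, for which $J\sL w-tP\sN w$ is arbitrarily small. For $j\in S$ the $j$-th entry of this expression is
$$
(J-\tfrac t2)\big(w_j-R\,B_{j-1}w_{j-1}\big),\qquad R=(J-\tfrac t2)^{-1}(J+\tfrac t2).
$$
The matrix $R$ is the rotation by $\theta=-2\arctan(t/2)$. So the operator of the rotated cocycle is not invertible.
\end{proof}

The next proposition takes the place of Franks' lemma. The elliptic orbit it provides is in general much shorter than $\Gamma$.

\begin{proposition}\label{elliptic}
Let $\Gamma$ be a hyperbolic closed orbit of $H[h_1]$ with $b=b(\Gamma)\ge C$. Let $p\in\Gamma\cap\Sigma_1$ and $W=\max\{b,\|h_1\|_{C^3}\}$. Then there is $h_2$ with
$$
\|h_2\|_{C^2}\le C/b,\qquad\|h_2\|_{C^3}\le W^{500},
$$
such that $H[h_1,h_2]$ has an elliptic closed orbit passing within $1/b$ of $p$.
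\end{proposition}

\begin{proof}
All steps belong to $H[h_1]$, so $\Lambda\le W$.

\smallskip
\noindent\emph{Windows.}
Let $\Gamma$ be at $x\in\Sigma_1$ at time $0$. Let $t_+>0$ and $t_-<0$ be the times nearest to $0$ with
$$
|s(t_+)|=W^{-20}|s(0)|,\qquad|u(t_-)|=W^{-20}|u(0)|.
$$
We call $[t_-,t_+]$ the \emph{window} of $x$. By \eqref{rates}, $|t_\pm|\le W^3$. For $0\le t\le t_+$,
$$
\|\Phi^t(x)\|\le C\big(|s(0)||u(t)|+|u(0)||s(t)|\big)\le CbW^{20},
$$
and the same bound holds for $t_-\le t\le0$. So $\|\Phi^t(x)\|\le W^{22}$ on the window and for one step beyond it. Within one step of $t_\pm$ we have $|v^g|\le CW^{-19}|g|$.

\smallskip
\noindent\emph{Shadowing near $\Gamma$.}
Let $\rho=W^{-110}$. Say that a loop is \emph{near $\Gamma$} if its jumps are at most $\rho$ and each $x_j$ is within $\rho$ of $\Gamma\cap\Sigma_1$. Index such a loop periodically by $\Zz$, and choose $x\in\Gamma\cap\Sigma_1$ within $\rho$ of $x_0$. Let $\bar x_j\in\Gamma$ be the images of $x$ under the holonomies of the loop.

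On the window of $x$, and one step beyond, these points are defined and
$$
|x_j-\bar x_j|\le W^{48}\rho .
$$
This follows by induction on $|j|$. There are at most $CW^3$ steps. Each adds to the linearized equation an error of at most $C\rho+CW(W^{48}\rho)^2\le C\rho$, and each error is amplified by at most $W^{44}$. In particular, the derivatives of the holonomies at $x_j$ and at $\bar x_j$ differ by at most $W^{-60}$.

Let $v^g_j$ be the value of \eqref{v} at the time of $\bar x_j$ if that time is in the window, and $0$ otherwise. For the operator $\sL$ of the loop we get
\begin{equation}\label{parametrix}
|v^g_j|\le CW|g|,\qquad|(\sL v^g)_j-\delta_{j0}\,g|\le CW^{-19}|g|,
\end{equation}
and both sequences vanish for $|j|>CW^3$.

Do the same at every index, periodically, and add up. We obtain an operator $\sG$ on periodic sequences with $\|\sG\|_\infty\le CW^4$ and $\|\sL\sG-I\|_\infty\le CW^{-16}$. As the space has finite dimension, $\sL$ is invertible and $\|\sL^{-1}\|_\infty\le W^5$. Lemma~\ref{newton} now gives:
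\begin{enumerate}
\item[(S)] a loop near $\Gamma$ with jumps at most $\epsilon\le\rho$ becomes a closed orbit after a displacement of size at most $2W^5\epsilon$.
\end{enumerate}

\smallskip
\noindent\emph{Isolating the weakest point.}
Let $z\in\Gamma\cap\Sigma_1$ be within bounded time of a point where the maximum defining $b$ is attained. Tile the plane by squares of diameter $W^{-120}$. Form a directed graph whose vertices are the squares meeting $\Gamma\cap\Sigma_1$ and whose edges are the steps of $\Gamma$. It is strongly connected. So it has a closed path with at most $CW^{240}$ edges through the squares of $p$ and $z$.

This path is a loop near $\Gamma$. By (S) it yields a closed orbit, possibly covered several times, with at most $CW^{240}$ steps. Its points $x_j$ are within $2W^{-115}$ of $\Gamma\cap\Sigma_1$. Two of them, marked $p'$ and $z'$ and possibly equal, are within $3W^{-115}$ of $p$ and $z$.

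Suppose that at some other time this loop crosses $\Sigma$ within $W^{-400}$ of $z'$. Cut it there and at $z'$. Keep the piece containing $p'$, and mark its initial point as the new $z'$. This is a loop with one jump, of size at most $W^{-400}$, and with no more steps than before. Close it by (S), and repeat.

Each operation moves the marked points, and increases the distance from the $x_j$ to $\Gamma\cap\Sigma_1$, by at most $3W^{-395}$. It shortens the loop by at least $t_0-CW^{240-395}\ge t_0/2$. So there are at most $CW^{240}$ operations, and the total drift is at most $CW^{-155}$. Thus all the loops are near $\Gamma$, as required. We end with a simple closed orbit $\Gamma'$ near $\Gamma$ such that
\begin{equation}\label{isolated}
|p'-p|,\ |z'-z|\le W^{-114},\qquad\Gamma'\cap B(z',W^{-400})=\{z'\}.
\end{equation}

\smallskip
\noindent\emph{Rotating.}
Index $\Gamma'$ so that $x_0=z'$, and construct the sequence $v^g$ with $x=z$. By the choice of $z$, for a suitable unit vector $g$ the integral of $|v^g(t)|^2$ over $\Rr$ is at least $b^2/C$. The part outside the window is at most $Cb^4W^{-40}$. Together with \eqref{parametrix}, this gives
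$$
\|v^g\|_2\ge b/C,\qquad\|\sL v^g\|_2\le2 .
$$
Let $Y$ be the set of points $x_j$ with $j$ in the window or one step beyond, and let $S=\{j\colon x_j\in Y\}$. By Lemma~\ref{spectral}, there is $|\theta|\le C/b$ such that rotating by $\theta$ at all points of $Y$ makes $\Gamma'$ non-hyperbolic. By section~\ref{types}, a slight change of one angle makes it elliptic.

It remains to realize these rotations. Lemma~\ref{linear} applies on $B(z,\rho)$ along the window, with $L=W^{22}$. So for each $y\in Y$, a holonomy sending $z'$ to $y$ maps $B(z',W^{-400})$ onto a set containing $B(y,W^{-430})$. By \eqref{isolated}, the latter disc meets $\Gamma'$ only at $y$. Let $h_2$ be the sum over $Y$ of the functions of Lemma~\ref{rotate} with $r=W^{-430}$. Their supports are disjoint, so the stated bounds hold. The orbit $\Gamma'$ persists and is now elliptic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm 1}}

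We assume that $H$ cannot be approximated as stated, and prove that $\EE$ is Anosov.

Choose a small disc $\Delta\subset\Sigma_0$ centered on the orbit of a point of $U\cap\EE$. For all Hamiltonians $C^2$-close to $H$, the orbits passing near $\Delta$ meet $U$. So there is $\epsilon_0>0$ such that no $H[h_1,h_2]$ with $\|h_1\|_{C^{2+\alpha}},\|h_2\|_{C^{2+\alpha}}<\epsilon_0$ has an elliptic closed orbit passing within $\epsilon_0$ of $\Delta$.

If $W\le b^{10D}$ in Proposition~\ref{elliptic}, then \eqref{interp} gives
$$
\|h_2\|_{C^{2+\alpha}}\le Cb^{-1+\alpha(1+5000D)}\le Cb^{-1/3}.
$$
This is where the value of $\alpha_0$ is used. In view of section~\ref{types}, there is thus $b_0$ with the following property. If $\|h\|_{C^{2+\alpha}}<\epsilon_0$, then every closed orbit $\Gamma$ of $H[h]$ through $\Delta$ is hyperbolic and
\begin{equation}\label{bound}
b(\Gamma)\le\max\big\{b_0,\ \|h\|_{C^3}^{1/(10D)}\big\}.
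\end{equation}

We first show that the periodic points of $H$ itself are dense in $\Delta$. Given $z_*\in\Delta$, take $\epsilon$, $h$ and a closed orbit $\Gamma$ from Proposition~\ref{closing}. For small $\epsilon$, \eqref{bound} gives $b(\Gamma)\le\epsilon^{-1/10}$. Then $\|\sL^{-1}\|_\infty\le C\epsilon^{-2/5}$ by \eqref{inverse}.

Replace each step of $\Gamma$ by the nearby step of $H$ with the same initial point. We obtain a loop of $H$ with jumps at most $C\epsilon$, whose operator differs from $\sL$ by at most $C\epsilon$. Lemma~\ref{newton} applies to it with $\Lambda=1$. Hence $H$ has a closed orbit passing within $C\epsilon^{3/5}$ of $z_*$, which proves the density.

The rest is a standard argument, as in~\cite{N}. Let $O$ be the union of the orbits of $H$ through $\Delta$. It is open in $\EE$, and closed orbits are dense in it. By \eqref{bound} with $h=0$, they all satisfy \eqref{rates} with $b=b_0$. These estimates pass to the limit. So $\Phi^t$ is uniformly hyperbolic over $\overline O$, that is, $\overline O$ is a hyperbolic set.

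Since $O$ is open and invariant, it contains the stable and unstable manifolds of its closed orbits. By continuity, $\overline O$ contains the local stable and unstable manifolds of all its points. Let $x\in\overline O$. The local weak stable manifolds of the points on the local strong unstable manifold of $x$ fill a neighborhood of $x$ in $\EE$, by invariance of domain. So $\overline O$ is open and closed in the connected set $\EE$. Hence $\EE=\overline O$ is Anosov. \qed

\section{Proof of Theorem \ref{thm 2}}\label{section:generic}

Let $\mathcal M\subset\HH^{2+\alpha}\times\Rr$ be the set of pairs $(H,e)$ such that $H^{-1}(e)$ avoids $\partial M$ and the critical points of $H$. It is open, and it is dense by Sard's theorem. Fix a countable basis of connected open sets of $M$. For $U$ in this basis, let $\mathcal O_U$ be the set of pairs in $\mathcal M$ for which one of the following holds:
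\begin{itemize}
\item $H^{-1}(e)$ does not meet $\overline U$;
\item an Anosov component of $H^{-1}(e)$ meets $U$;
\item an elliptic closed orbit in $H^{-1}(e)$ meets $U$.
\end{itemize}
Each condition is open. If the first one fails, we can approximate $(H,e)$ by a pair in $\mathcal M$ with a smooth Hamiltonian whose level meets $U$. By Theorem~\ref{thm 1} that pair is in the closure of $\mathcal O_U$. So $\mathcal O_U$ is open and dense, and $\mathcal O=\bigcap_U\mathcal O_U$ is residual.

Let $(H,e)\in\mathcal O$, and let $\EE$ be a component of $H^{-1}(e)$ that is not Anosov. Every small basic set that meets $\EE$ misses the other components. It therefore meets an elliptic closed orbit in $\EE$. By the Kuratowski--Ulam theorem, for generic $H$ the set of $e$ with $(H,e)\in\mathcal O$ is residual. This is the first assertion.

A generic $H$ is also non-constant on every basic set $U$. Then $H(U)$ contains an interval, and hence one of these energies. This gives the second assertion. \qed

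\medskip

We finish with the version for maps. Genericity refers to the $C^{1+\alpha}$ closure of the smooth diffeomorphisms preserving a given area form.

\begin{corollary}\label{maps}
Let $f$ be a smooth diffeomorphism of a closed connected surface $S$ that preserves an area form and is not Anosov. For any non-empty open $U\subset S$, the map $f$ is a $C^{1+\alpha}$ limit of smooth diffeomorphisms, Hamiltonian isotopic to $f$, with an elliptic periodic point in $U$. Hence a $C^{1+\alpha}$-generic area-preserving diffeomorphism of $S$ is Anosov or has dense elliptic periodic points.
\end{corollary}

\begin{proof}
Let $M$ be the product of the mapping torus of $f$ with an interval $|E|\le1$. Give it the sum of the area form and $dt\wedge dE$, and let $H=E$. The flow on $H^{-1}(0)$ is the suspension of $f$. Apply Theorem~\ref{thm 1} to a flowbox over $U$. The zero level of the perturbed Hamiltonian is a graph $E=-K(t,z)$, with $K$ smooth and $C^{2+\alpha}$-small. Its return map to $t=0$ is $f$ composed with the time-one map of $K$, and this is $C^{1+\alpha}$-close to $f$.

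It follows that the maps that are Anosov or have an elliptic periodic point in $U$ form an open and dense set. Intersect these sets over a countable basis.
\end{proof}

\end{document}
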